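\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\W{{\mathcal W}}
\def\U{{\mathcal U}}
\def\G{{\mathcal G}}
\def\pa{{\mathcal P}}
\def\Spe{{\mathfrak S}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\type}{{\tt type}}

\title{Point modules and isomorphisms of elliptic algebras}
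\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We relate two objects attached to a pair of coprime integers $n>k\geq1$: the elliptic algebra $Q_{n,k}(E,\tau)$ of Feigin and Odesskii, and the cyclic quotient singularity $\frac1n(1,k)$. We determine the point scheme of the algebra. It is smooth and does not depend on $\tau$. It is a disjoint union of explicit varieties, one for each irreducible component of the versal deformation space of the singularity. The characteristic variety corresponds to the Artin component.

Every point module is produced by a word of elementary moves. Following the types of bundles along the word, we obtain the quadratic form which polarizes the point scheme. With this form we classify the algebras $Q_{n,k}(E,\tau)$ up to isomorphism and find their graded automorphisms.
\end{abstract}

\maketitle

\section{Introduction}
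Elliptic algebras first appeared in Sklyanin's work on the eight-vertex model. In 1989 Feigin and Odesskii \cite{FO1} defined a family $Q_{n,k}(E,\tau)$ of quadratic algebras with $n$ generators. It depends on coprime integers $n>k\geq 1$, an elliptic curve $E$ and a point $\tau\in E$ with $n\tau\neq0$. Since the work of Artin, Tate and Van den Bergh \cite{ATV}, the study of such an algebra begins with its point modules, which play the role of points of a noncommutative projective space.
\medskip

For $k=1$ the point modules are known. They are parametrized by $E$, except for $n=4$, when there are four more \cite{ATV,SS,Sm}. For general $k$ Feigin and Odesskii found one family of point modules, called the characteristic variety. Its geometry was described by Chirvasitu, Kanda and Smith \cite{CKS2}. The problem of finding all point modules remained open.

A second problem is as old as the algebras. It is stated in \cite[\S1, Remark 3]{FO1} that the only isomorphisms in the family are those which invert $k$ modulo $n$. In the introduction to \cite{CKS1} it is observed that this statement has to be corrected, and that the complete list of isomorphisms is not known. We solve both problems, for all $n$, $k$, $E$ and $\tau$.
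\medskip

Our method resembles Weber's calculus of elliptic classes of link patterns \cite{We}. There a class is obtained from a minimal one by a word of elliptic Demazure operators. Each function has a \emph{type}, which is a quadratic form recording the line bundle of which the function is a section. The condition of \emph{purity}, i.e.~the equality of types, forces the spectral parameter of each operator, and the type of the result is computed along the word.

The relations of $Q_{n,k}(E,\tau)$ come from an $R$-matrix which is a vector-valued version of that operator. In our setting the minimal object is a skyscraper sheaf, the moves are spherical twists, and the role of link patterns is played by convex lattice paths. The quadratic form obtained at the end of the word is the invariant which distinguishes the algebras. We borrow the notions of type and purity from \cite{We}, but none of its theorems.

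\begin{theorem}[Summary] Assume that $n\tau\neq 0$ in $E$.
\begin{itemize}
\item The point scheme $X\subset\PP^{n-1}$ of $Q_{n,k}(E,\tau)$ is smooth and does not depend on $\tau$.
\item It is a disjoint union of varieties $X_\pa$, indexed by the irreducible components of the versal deformation space of $\frac1n(1,k)$. Each $X_\pa$ is a quotient of a subgroup of a power of $E$ by a product of symmetric groups.
\item The characteristic variety is the unique component of maximal dimension. It parametrizes all point modules if and only if the deformation space is irreducible.
\item Let $k\neq n-1$ and $c=\gcd(n,k+1)$. Then $Q_{n,k}(E,\tau)\simeq Q_{n,l}(E',\tau')$ if and only if $l\equiv k^{\pm1}\bmod n$ and $(E,c\tau)\simeq(E',c\tau')$.
\end{itemize}
\end{theorem}

The precise statements are given in \S\ref{results}. Torsion points $\tau$ and curves with complex multiplication are allowed. The excluded algebra $Q_{n,n-1}(E,\tau)$ is a polynomial ring \cite{CKS1}.
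\medskip

Several other ideas come from earlier work:
\begin{itemize}
\item the description of the $R$-matrix by residues of maps between stable bundles is due to Polishchuk \cite{P2};
\item in the semiclassical limit the symplectic leaves, among them the points of the characteristic variety, are described by isomorphism classes of bundles \cite{FO2,P1};
\item the lattice paths which we meet are the M-resolutions of \cite{BC}, and their description by transvections is known in almost toric geometry, see \cite{Ev};
\item the isomorphisms on our list were known \cite{FO1,CKS1,CKS4}, and so were the automorphisms for $n\leq4$ \cite{ATV,SSt}. The new statement is that the list is complete.
\end{itemize}

\tableofcontents

\section{Background}
Let $E=\C/\Lambda$, where $\Lambda=\Z+\Z\eta$ and ${\rm Im}\,\eta>0$. Put $e(z)=e^{2\pi{\rm i}z}$. We fix $\tau\in\C$ such that
$$h:=n\tau\notin\Lambda\,.$$
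Let $0<k^*<n$ be the inverse of $k$ modulo $n$. The theta functions $\theta_j$, $j\in\Z/n$, of \cite[Prop.~2.6]{CKS1} satisfy
\begin{equation}\label{theta}
\begin{gathered}
\theta_j(z+\tfrac1n)=e(\tfrac jn)\,\theta_j(z)\,,\qquad
\theta_j(z+\tfrac\eta n)=C\,e(-z)\,\theta_{j+1}(z)\,,\\
\theta_j(-z)=-e(-nz+\tfrac jn)\,\theta_{-j}(z)\,,
\end{gathered}
\end{equation}
where $C\neq 0$ does not depend on $j$. The zeros of $\theta_j$ are simple and form the set $-\frac jn\eta+\frac1n\Z+\Z\eta$.

Let $V$ be the vector space with the basis $x_i$, $i\in\Z/n$. The algebra $Q_{n,k}(E,\tau)$ is the quotient of the tensor algebra of $V$ by the relations
\begin{equation}\label{relations}
f_{ij}(\tau)=\sum_{t\in\Z/n}\frac{\theta_{j-i+(k-1)t}(0)}{\theta_{j-i-t}(-\tau)\,\theta_{kt}(\tau)}\;x_{j-t}\otimes x_{i+t}\,.
\end{equation}
Their span is denoted by $\Rel=\Rel(\tau)$. If $\tau$ has infinite order, then $\dim\Rel=\binom n2$ by \cite[Theorem 1.1]{CKS3}. By semicontinuity of rank we have for every $\tau$
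\begin{equation}\label{upper}\dim\Rel\leq\tbinom n2\,.\end{equation}

A point module is a cyclic graded module with the Hilbert series $(1-t)^{-1}$. Let $\PP=\PP(V^*)$ be the space of lines in $V^*$, and let
$$\Gamma\subset\PP\times\PP$$
be the zero scheme of $\Rel$. By \cite[\S3]{ATV} point modules are represented by the inverse limit of the schemes
$$\Gamma_d=\{(p_1,\dots,p_d)\in\PP\times\dots\times\PP\;:\;(p_i,p_{i+1})\in\Gamma\text{ for all }i\}\,.$$
This limit is the \emph{point scheme}. If $\Gamma$ is the graph of an automorphism of a subscheme $X\subset\PP$, then $\Gamma_d\simeq X$ for all $d\geq2$, and the point scheme is $X$.
\medskip

For a coherent sheaf $\G$ on $E$ we put $v(\G)=(\rk\G,\deg\G)$ and call it the class of $\G$. We write $a(\G)\in E$ for the sum of a divisor of $\det\G$. The pair $(v,a)$ is the \emph{type} of the sheaf. It is additive in exact sequences. With
$$\la(\rho,d),(\rho',d')\ra=\rho d'-d\rho'$$
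and $\hom=\dim\Hom$, Riemann-Roch theorem and Serre duality give
\begin{equation}\label{RR}\hom(\G,\G')-\hom(\G',\G)=\la v(\G),v(\G')\ra\,.\end{equation}
We use the following facts, see \cite{At}, \cite[Ch.~14]{P3}. Skyscraper sheaves $\OO_x$ count as stable.
\begin{enumerate}[(i)]
\item A sheaf is stable if and only if its endomorphisms are scalars. Its class is then primitive. Stable sheaves of a given class are parametrized by $a\in E$, and there is a universal family.
\item Every sheaf is the direct sum of its Harder-Narasimhan factors.
\item Semistable sheaves of a fixed slope form a direct sum of blocks, one for each stable sheaf of that slope. Each block is equivalent to the category of $\C[[t]]$-modules of finite length.
\end{enumerate}

\begin{lemma}\label{twist}
Let $A$ and $\U$ be stable bundles with $r=\la v(A),v(\U)\ra>0$. The evaluation map
$$A^{\oplus r}\simeq\Hom(A,\U)\otimes A\longrightarrow\U$$
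is either surjective, or injective with a stable cokernel.
\end{lemma}
\begin{proof}
Its cone is the image of $\U$ under the spherical twist by $A$, which is an autoequivalence of the derived category \cite{ST}. Hence the cone has only scalar endomorphisms. A complex on a smooth curve is the sum of its shifted cohomology sheaves. Thus only one of them is nonzero, and it is stable by (i).
\end{proof}
In the injective case the cokernel is denoted by $T_A\U$.

\section{Lattice paths and cyclic quotient singularities}\label{patterns}
The move $\U\mapsto T_A\U$ acts on classes by a transvection. We need the words of such moves which join the class of a point with $(n,-k)$.

\begin{definition}\label{defpattern}\rm
A \emph{pattern} for $(n,k)$ is a sequence $\pa=(\alpha_1,\dots,\alpha_s)$ of primitive vectors in $\Z^2$, with positive first coordinates and non-decreasing slopes, such that the recursion
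$$v_0=(0,1)\,,\qquad r_i=\la\alpha_i,v_{i-1}\ra\,,\qquad v_i=v_{i-1}+r_i\alpha_i$$
gives $r_i>0$ for all $i$, and $v_s=(n,-k)$. The group of permutations fixing the sequence $\pa$ is denoted by $\Spe_\pa$.
\end{definition}

The vectors $v_i$ are primitive, and
$$\la\alpha_i,v_i\ra=r_i\,,\qquad\la v_i,v_{i-1}\ra=r_i^2\,.$$
If $\alpha_i=\alpha_{i+1}$, then $r_i=r_{i+1}$. The points $v_0,\dots,v_s$ form a convex path in the triangle with the vertices $0$, $(0,1)$, $(n,-k)$. In particular there are finitely many patterns.

Write
$$\frac nk=[n_1,\dots,n_g]=n_1-\frac1{n_2-\frac1{\ddots}}\,,\qquad n_i\geq2\,.$$
Recall that $n/k^*=[n_g,\dots,n_1]$. The vectors defined by $v_0=(0,1)$, $v_1=(1,0)$ and $v_{i-1}+v_{i+1}=n_iv_i$ give a pattern with $s=g+1$ and all $r_i=1$. We denote it by $\pa^{\min}$. For this pattern $\alpha_i=\alpha_{i+1}$ exactly when $n_i=2$.
\medskip

The cone spanned by $(0,1)$ and $(n,-k)$ defines the singularity $\frac1n(1,k)$. The rays $v_i$ of a pattern define its toric partial resolution $Z_\pa$. The $i$-th segment of the path has lattice length $r_i$ and lattice distance $r_i$ from the origin. So the corresponding point of $Z_\pa$ is smooth or is a Wahl singularity of index $r_i$. Convexity means that the canonical class is nef on the exceptional curves. The pattern $\pa^{\min}$ gives the minimal resolution.

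If we erase the rays between equal vectors $\alpha_i$, we obtain a partial resolution with T-singularities and relatively ample canonical class, i.e.~a P-resolution. Conversely, every P-resolution is toric, and the length of each of its segments is a multiple of the distance from the origin \cite[\S3]{KSB}, \cite{Al}. Cutting the segments we recover a pattern. By \cite[Theorem 3.9]{KSB} we get the bijections
$$\text{patterns}\;\longleftrightarrow\;\text{P-resolutions}\;\longleftrightarrow\;
\begin{pmatrix}\text{irreducible components of}\\ \text{the versal deformation space}\end{pmatrix}.$$

The next lemma is a form of the known fact that the Artin component has the largest Milnor number.

\begin{lemma}\label{longest}
If $\pa\neq\pa^{\min}$, then $s<g+1$.
\end{lemma}
\begin{proof}
Complete both fans by the same smooth cones. For a projective rational surface with Wahl singularities, the sum of $K^2$ and the Picard number is $10$, see \cite[Prop.~2.6]{HP}. So it is enough to show that $K^2>K_{\min}^2$, where $K$ and $K_{\min}$ are the pull-backs of the two canonical divisors to a common toric resolution.

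The path of $\pa^{\min}$ bounds the convex hull of the nonzero lattice points of the cone. The path of $\pa$ is different, and it lies in that hull. Therefore $D=K-K_{\min}$ is a nonzero effective divisor supported over the singular point. Thus $D\cdot K\geq0$ and $D^2<0$, and
$K^2-K_{\min}^2=2D\cdot K-D^2>0$.
\end{proof}

\section{The main results}\label{results}
For a pattern $\pa$ we define
$$Y_\pa=\Big\{(a_1,\dots,a_s)\in E^s\;:\;\sum r_ia_i=0\Big\}\,,\qquad X_\pa=Y_\pa/\Spe_\pa\,.$$
The variety $X_\pa$ has dimension $s-1$, and it has $\gcd(r_1,\dots,r_s)^2$ connected components.

\begin{theorem}\label{points}
There is a smooth closed subvariety $X\subset\PP$, independent of $\tau$, with the following properties:
\begin{enumerate}[(i)]
\item $X$ is isomorphic to the disjoint union of the varieties $X_\pa$, over all patterns for $(n,k)$;
\item the scheme $\Gamma$ is the graph of an automorphism $\sigma$ of $X$, hence $X$ is the point scheme of $Q_{n,k}(E,\tau)$;
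\item on $X_\pa$ the automorphism $\sigma$ is induced by the translation
$$a_i\mapsto a_i+\la\alpha_i,(n,-k-1)\ra\,\tau\,.$$
\end{enumerate}
\end{theorem}

We write $X^{\min}$ for $X_{\pa^{\min}}$. By Lemma \ref{longest} it is the unique irreducible component of $X$ of maximal dimension, which is $g$. The characteristic variety is an irreducible $g$-dimensional family of point modules \cite{CKS2}, so it is equal to $X^{\min}$.
\medskip

Let $c=\gcd(n,k+1)=\gcd(n,k^*+1)$. Put $\kappa=2$ if $k=k^*\neq1$, and $\kappa=1$ otherwise. Isomorphisms of elliptic curves are assumed to preserve the origin.

\begin{theorem}\label{isomorphisms}
Let $k\neq n-1$, $n\tau\neq0$ and $n\tau'\neq0$.
\begin{enumerate}[(i)]
\item The algebras $Q_{n,k}(E,\tau)$ and $Q_{n,l}(E',\tau')$ are isomorphic if and only if $l\in\{k,k^*\}$ and there is an isomorphism $\varepsilon\colon E\to E'$ with $\varepsilon(c\tau)=c\tau'$.
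\item Every graded isomorphism is, up to a scalar, a composition of the maps listed in Lemma \ref{standard}. The group of graded automorphisms of $Q_{n,k}(E,\tau)$ modulo scalars has the order
$$\kappa\,n^2\cdot\#\{\varepsilon\in\Aut(E)\;:\;\varepsilon(c\tau)=c\tau\}\,.$$
\end{enumerate}
\end{theorem}

Theorem \ref{points} is proved in \S\S\ref{pure}--\ref{smooth}, and Theorem \ref{isomorphisms} in \S\S\ref{typesection}--\ref{tausection}.

\section{The $R$-matrix as a pure function}\label{pure}
Define $R(z)\in\End(V\otimes V)$ by
$$R(z)(x_i\otimes x_j)=\frac{\theta_0'(0)}n\sum_{t\in\Z/n}\frac{\theta_{j-i+(k-1)t}(\frac zn+\tau)}{\theta_{j-i-t}(\frac zn)\,\theta_{kt}(\tau)}\;x_{j-t}\otimes x_{i+t}\,.$$
The space $\Rel$ is the image of $R(-h)$. The poles of $R$ are simple and lie in $\Lambda$. The residue at $0$ is the identity. Let
$$Sx_i=e(-\tfrac{ki}n)\,x_i\,,\qquad Tx_i=x_{i-1}\,,\qquad\text{so that}\quad ST=e(\tfrac kn)\,TS\,.$$
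The operator $R(z)$ commutes with $S\otimes S$ and $T\otimes T$. From \eqref{theta} we obtain
\begin{equation}\label{Rtype}
\begin{aligned}
R(z+1)&=(S\otimes1)\,R(z)\,(1\otimes S^{-1})\,,\\
R(z+\eta)&=e(-\tau)\,(T\otimes1)\,R(z)\,(1\otimes T^{-1})\,.
\end{aligned}
\end{equation}
Thus $R$ is pure: it is a section of a single bundle. We now describe this section without theta functions.
\medskip

Let $\U$ and $\U'$ be non-isomorphic stable bundles of the same class. Then $\Hom(\U,\U')=\Ext^1(\U,\U')=0$. Hence for $p\in(\U|_0)^*$ and $b\in\U'|_0$ there is a unique meromorphic map
$$\phi_{p,b}\colon\U\to\U'$$
which is regular outside $0$, and has at $0$ at most a simple pole, with the residue $x\mapsto-p(x)\,b$. We define a linear map
$$R_{\U,\U'}\colon\;\U|_h\otimes\U'|_0\to\U|_0\otimes\U'|_h\,,\qquad
(p\otimes1)R_{\U,\U'}(x\otimes b)=\phi_{p,b}(h)\,x\,.$$
Its image is denoted by $\Rel(\U,\U')$.

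Let $\W$ be the bundle whose sections are the $V$-valued functions with
$$f(z+1)=Sf(z)\,,\qquad f(z+\eta)=e(\tfrac{kz}n)\,Tf(z)\,.$$
Taking determinants we find $v(\W)=(n,-k)$. Since $S$ and $T$ are unitary, an endomorphism of $\W$ is a bounded entire function. It is therefore a constant commuting with $S$ and $T$, i.e.~a scalar. So $\W$ is stable.

Let $L_u=\OO([u]-[0])$ be the line bundle with the multipliers $1$ and $e(u)$. Put
$$\W'=\W\otimes L_\tau\,.$$
Then $a(\W')=a(\W)+h$, hence $\W'\not\simeq\W$. The fibres of both bundles at any $z\in\C$ are identified with $V$.

\begin{lemma}\label{residue}
We have $R(-h)=R_{\W,\W'}$, and so $\Rel=\Rel(\W,\W')$. Moreover, $R$ is the only function satisfying \eqref{Rtype} with at most simple poles, all in $\Lambda$, and with the residue $1$ at $0$.
\end{lemma}
\begin{proof}
Set $\phi(z)x=(p\otimes1)R(-z)(x\otimes b)$. Since $R$ commutes with $S\otimes S$ and $T\otimes T$, the relations \eqref{Rtype} give
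$$\phi(z+1)=S\phi(z)S^{-1}\,,\qquad\phi(z+\eta)=e(\tau)\,T\phi(z)T^{-1}\,.$$
So $\phi$ is a meromorphic map $\W\to\W'$. Comparing residues we get $\phi=\phi_{p,b}$.

The entries of the difference of two functions as in the last claim are entire. They have the period $n$, and the shift by $n\eta$ multiplies them by $e(-h)$. We decompose the difference, composed with the flip of the factors, along the basis $S^iT^j$ of the first tensor factor. Each coefficient is a section of a line bundle of degree $0$ on $E$, whose $n$-th power is $L_{-h}\not\simeq\OO$. So it vanishes.
\end{proof}

For nonzero $p,q\in V^*$ let
$$F_p=\ker(p\colon\W\to\OO_0)\,,\qquad F'_q=\ker(q\colon\W'\to\OO_h)\,.$$
The space $\Hom(F_p,\W')\simeq\Ext^1(\OO_0,\W')$ has dimension $n$. It consists of the maps $\phi_{p,b}$, $b\in V$. We obtain:

\begin{corollary}\label{criterion}
The pair $(p,q)$ belongs to $\Gamma$ if and only if every map $F_p\to\W'$ has its image in $F'_q$.
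\end{corollary}

To compare $\W'$ with $\W$ we use the functor $\Theta(\G)=t_h^*\G\otimes L_{-(k+1)\tau}$, where $t_h$ is the translation by $h$. It preserves classes, and
\begin{equation}\label{Theta}
a(\Theta\G)=a(\G)+\la v(\G),(n,-k-1)\ra\,\tau\,.
\end{equation}
Comparing multipliers we see that $\Theta\W'=\W$, and that the induced map $\W'|_h\to\W|_0$ is the identity of $V$.

\begin{remark}\rm
For $k=1$ the operator $R$ is, up to transposition and shifts of arguments, the restriction of the Shibukawa-Ueno operator to theta functions of a fixed type \cite{FP}. That two-term operator is the elliptic Demazure operator of \cite{We}.
\end{remark}

\section{Moves decreasing the rank}
Let $\U$ and $\U'$ be non-isomorphic stable sheaves of the same class and of rank $\rho\geq0$. Let $p\colon\U\to\OO_x$ and $q\colon\U'\to\OO_y$ be surjections with the kernels $F$ and $F'$. As above $\hom(F,\U')=\rho$. (If $\rho=0$, then $F=0$.)

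We say that $p$ and $q$ are \emph{linked} if every map $F\to\U'$ has its image in $F'$. Equivalently, $\hom(F,F')=\rho$. Since $v(F)=v(F')$, the formula \eqref{RR} shows that this relation is symmetric.

\begin{lemma}\label{move}
Let $A$ be a stable bundle with $r=\la v(A),v(\U)\ra>0$. Suppose that the evaluation maps $A^{\oplus r}\to\U$ and $A^{\oplus r}\to\U'$ are injective, with the images in $F$ and $F'$. Then $p$ and $q$ are linked if and only if the induced maps
$$\bar p\colon T_A\U\to\OO_x\,,\qquad\bar q\colon T_A\U'\to\OO_y$$
are linked.
\end{lemma}
\begin{proof}
The sheaves $T_A\U$ and $T_A\U'$ are stable, of rank $\rho-r\rk A$. They are not isomorphic, because the difference of the determinants has not changed. Let $\bar F=F/A^{\oplus r}$.

A map $\phi\colon F\to\U'$ sends $A^{\oplus r}$ to the image of the evaluation map. So it induces $\bar\phi\colon\bar F\to T_A\U'$, and $q\phi=0$ if and only if $\bar q\bar\phi=0$. It remains to show that $\phi\mapsto\bar\phi$ is surjective. Its kernel is $\Hom(F,A^{\oplus r})$. By assumption $\hom(A,F)=r$, hence by \eqref{RR}
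$$\hom(F,A)=r-\la v(A),v(F)\ra=r-(r-\rk A)=\rk A\,.$$
Therefore the image has the dimension $\rho-r\rk A=\hom(\bar F,T_A\U')$.
\end{proof}

Let $A_1,\dots,A_s$ be stable bundles of non-decreasing slopes. We say that $p$ is \emph{given by the word} $(A_1,\dots,A_s)$ if, up to a scalar, it is the composition
\begin{equation}\label{chain}
\U=\U_s\to\U_{s-1}\to\dots\to\U_0\simeq\OO_x\,,\qquad\U_{i-1}=T_{A_i}\U_i\,.
\end{equation}
Here all the evaluation maps are required to be nonzero and injective.

\begin{theorem}\label{words}
The maps $p$ and $q$ are linked if and only if they are given by the same word.
\end{theorem}
\begin{proof}
If they are given by the same word, we apply Lemma \ref{move} until the rank is zero.

For the converse we use induction on $\rho$. For $\rho=0$ we take the empty word. Let $\rho>0$. Choose a stable subsheaf $A$ of $F$ or of $F'$, of the largest possible slope $\mu(A)$. By symmetry we may assume that $A\subset F$. Since $A$ is a proper subsheaf of $\U$, we have $\mu(A)<\mu(\U)$. Thus $r=\la v(A),v(\U)\ra>0$.

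All Harder-Narasimhan slopes of $F/A$ are at most $\mu(A)$, so
$$\Ext^1(F/A,\U')=\Hom(\U',F/A)^*=0\,.$$
Hence every map $A\to\U'$ extends to $F$, and therefore has its image in $F'$. So the evaluation map $A^{\oplus r}\to\U'$ is not surjective. By Lemma \ref{twist} it is injective. In particular $A$ is a subsheaf of the largest slope in $F'$ as well. Exchanging the roles of $p$ and $q$, we see that $A^{\oplus r}\to\U$ is injective, with the image in $F$.

By Lemma \ref{move} the maps $\bar p$ and $\bar q$ are linked, so they are given by a common word. Its last letter, if there is one, is a subsheaf of $F/A^{\oplus r}$, hence has the slope at most $\mu(A)$. We append $A$ to that word.
\end{proof}

\begin{remark}\rm
Comparing types in \eqref{chain} we get $y-x=a(\U')-a(\U)$. So the spectral parameter is forced, as in \cite{We}: a nonzero decomposable covector can annihilate the image of $R(z)$ only for $z\equiv-h \bmod\Lambda$.
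\end{remark}

\section{Independence of the order of moves}
We return to $\W$ and $\W'$. If $p\colon\W\to\OO_0$ is given by a word, then the classes $\alpha_i=v(A_i)$ form a pattern, and the points $a_i=a(A_i)$ satisfy
\begin{equation}\label{sum}\sum r_ia_i=a(\W)\,.\end{equation}
Conversely, take any pattern and any points $a_i$ satisfying \eqref{sum}. No sheaf has the class $-v_{i-1}$, so at each step Lemma \ref{twist} gives an injective evaluation map. By \eqref{sum} the chain \eqref{chain} for $\W$ ends with $\OO_0$, and the chain for $\W'$ ends with $\OO_h$. We obtain a point $(p,q)\in\Gamma$. By Corollary \ref{criterion} and Theorem \ref{words} all points of $\Gamma$ arise in this way.

For a stable bundle $A$ let $A^{(m)}$ be the object of its block which corresponds to $\C[t]/(t^m)$.

\begin{lemma}\label{kernel}
Let $(p,q)$ be given by a word. Then
$$F_p\simeq F'_q\simeq\bigoplus_A\big(A^{(m_A)}\big)^{\oplus r_A}\,.$$
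Here $A$ runs over the distinct letters, $m_A$ is the number of occurrences of $A$, and $r_A=r_i$ for $A=A_i$. Two words give the same $p$ if and only if they have the same pattern $\pa$ and differ by an element of $\Spe_\pa$. The same holds for $q$.
\end{lemma}
\begin{proof}
The bundle $F_p$ has an increasing filtration with the factors $A_s^{\oplus r_s},\dots,A_1^{\oplus r_1}$. Grouping equal slopes we obtain the Harder-Narasimhan filtration. The factor of the slope $\mu(A)$ is a subsheaf of $\W_i$, where $i$ is the last index with that slope.

Consider the part of this factor in the block of $A$ as a $\C[[t]]$-module. It has the length $m_Ar_A$. It is killed by $t^{m_A}$, since it has a filtration with $m_A$ semisimple layers. Its socle has the dimension at most $\hom(A,\W_i)=r_A$. Hence it is isomorphic to $(\C[t]/(t^{m_A}))^{\oplus r_A}$. The same argument applies to $F'_q$.

The Harder-Narasimhan polygon of $F_p$ determines the path $v_0,\dots,v_s$, and so the numbers $r_A$. Then $F_p$ determines the numbers $m_A$, and so the word up to $\Spe_\pa$. Conversely, $p$ and $q$ are linked and $F_p\simeq F'_q$. Hence $F_p\subset\W$ is the sum of the images of all maps $F'_q\to\W$. Therefore $p$ depends only on the isomorphism class of $F'_q$. The argument for $q$ is symmetric.
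\end{proof}

From now on we translate all the coordinates $a_i$ by one constant, depending on $\pa$, so that \eqref{sum} becomes the equation of $Y_\pa$.

\section{Smoothness of the point scheme}\label{smooth}
The chain \eqref{chain} can be formed over $Y_\pa$, using the universal families of the bundles $A_i$. The relative evaluation maps are injective on every fibre, so their cokernels are flat over $Y_\pa$. We get a morphism $Y_\pa\to\Gamma$. By the previous section these morphisms induce a bijective morphism
\begin{equation}\label{bijection}\coprod_\pa X_\pa\longrightarrow\Gamma\,.\end{equation}

\begin{lemma}\label{tangent}
Let $(p,q)\in\Gamma$ be given by a word of length $s$. Then $\dim T_{(p,q)}\Gamma\leq s-1$, and both projections $\Gamma\to\PP$ are injective on this tangent space.
\end{lemma}
\begin{proof}
Identify $F'_q$ with $F=F_p$. Every map from $F$ to $\W$ or to $\W'$ has its image in $F$.

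A tangent vector is a pair $(\tilde p,\tilde q)$ of covectors over the dual numbers, such that $(\tilde p\otimes\tilde q)R(-h)=0$. The kernels of $\tilde p$ and $\tilde q$ are first order deformations of $F$. Let $\xi,\xi'\in\Ext^1(F,F)$ be their classes. The class $\xi$ is the image of $\tilde p\in T_p\PP\subset\Hom(F,\OO_0)$ in the exact sequence
$$\Hom(F,\W)\xrightarrow{\;0\;}\Hom(F,\OO_0)\longrightarrow\Ext^1(F,F)\,.$$
So $\xi$ determines the vector in $T_p\PP$. Likewise $\xi'$ determines the vector in $T_q\PP$.

By Lemma \ref{residue} the map $\phi_{\tilde p,b}$ sends $\ker\tilde p$ to $\ker\tilde q$. Thus every $\phi\in\End F$ extends to a map between the two deformations, which means that $\phi\xi=\xi'\phi$. For $\phi=1$ we get $\xi=\xi'$. This proves the claim about the projections.

We also see that $\xi$ commutes with $\End F$. By Serre duality $\xi$ is determined by the linear form $\phi\mapsto\tr(\xi\phi)\in H^1(\OO_E)$, and this form vanishes on commutators. It vanishes on $1$ too, because the determinant of $\ker\tilde p$ is constant.

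By Lemma \ref{kernel} the algebra $\End F$ is block triangular. Its diagonal blocks are the algebras of $r_A\times r_A$ matrices over $\C[t]/(t^{m_A})$. The elements of the other blocks are commutators with idempotents. Hence
$$\dim\End F/[\End F,\End F]\leq\sum_Am_A=s\,.$$
The identity is not a sum of commutators, since its trace is $n$. So $\xi$ lies in a space of dimension at most $s-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{points}]
The image of $X_\pa$ in $\Gamma$ has pure dimension $s-1$. By Lemma \ref{tangent} the scheme $\Gamma$ is smooth. A proper bijective morphism from a reduced complex variety to a smooth one is an isomorphism, so \eqref{bijection} is an isomorphism. By Lemmas \ref{kernel} and \ref{tangent} both projections $\Gamma\to\PP$ are closed embeddings.

The image $X$ of the first projection consists of the maps $\W\to\OO_0$ given by words. It does not depend on $\tau$. The image of the second one consists of the maps $\W'\to\OO_h$ given by words. Now $q\colon\W'\to\OO_h$ is given by $(A_1,\dots,A_s)$ if and only if the same covector $q\colon\W\to\OO_0$ is given by $(\Theta A_1,\dots,\Theta A_s)$. So the two images are equal, and (iii) follows from \eqref{Theta}.
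\end{proof}

\section{The basic examples}
\begin{example}\rm
Let $k=1$ and $n\geq3$. Then $\pa^{\min}=((1,-1),(n-1,-1))$ and $X^{\min}=E$. The automorphism $\sigma$ moves $a_1$ by $(n-2)\tau$. The singularity is the cone over the rational normal curve of degree $n$. Its deformation space is reducible only for $n=4$, which is Pinkham's example. The second pattern consists of the single vector $(2,-1)$, with $r_1=2$. It gives $X_\pa=E[2]$. These are the four exceptional point modules of the Sklyanin algebra \cite{SS}.
\end{example}

\begin{example}\rm
For $(n,k)=(8,3)$ the pattern $((2,-1),(2,-1))$ has $r_1=r_2=2$. The variety $X_\pa\subset\Sym^2E$ is the preimage of $E[2]$ under the sum map. It consists of four copies of $\PP^1$. I believe that these lines have been noticed before; compare the discussion of point modules in \cite{CKS2}.
\end{example}

\begin{example}\rm
The singularity $\frac1{19}(1,7)$ has three P-resolutions \cite[\S3]{KSB}. So the point scheme of $Q_{19,7}(E,\tau)$ has three components:
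$$\begin{array}{l|l|l}
\pa&(r_i)&X_\pa\\ \hline
(1,-1),(2,-1),(8,-3),(8,-3)&1,1,1,1&E\times\Sym^2E\\
(1,-1),(5,-2),(8,-3)&1,2,1&E\times E\\
(2,-1),(5,-2)&2,3&E
\end{array}$$
The second pattern is obtained from the first one by deleting the vertex $v_i$ with $n_i=4$. In any $\pa^{\min}$ one can delete any set of non-adjacent vertices of this kind. Hence the number of components of positive dimension is not bounded.
\end{example}

\section{The type of the hyperplane bundle}\label{typesection}
The type of a line bundle on an abelian variety is its numerical class, written as a quadratic form. For a homomorphism $\ell$ to an elliptic curve, $\ell^2$ stands for the pull-back of the class of a point. Products are defined by polarization. (In \cite{We} this class is written as $\frac12\ell^2$.)

For a pattern we define rational numbers $b_1,\dots,b_{s-1}$ by
\begin{equation}\label{bi}\frac{v_{i-1}}{r_i^2}+\frac{v_{i+1}}{r_{i+1}^2}=b_iv_i\,.\end{equation}
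This makes sense, because the left side pairs to zero with $v_i$. On $Y_\pa$ we consider the functions $z_i=r_1a_1+\dots+r_ia_i$. Note that $z_0=z_s=0$.

\begin{theorem}\label{typetheorem}
On each component of $Y_\pa$ the pull-back of $\OO_\PP(1)$ has the type
$$\sum_{i=1}^{s-1}b_iz_i^2-2\sum_{i=1}^{s}\frac{z_{i-1}z_i}{r_i^2}\,.$$
\end{theorem}
In other words, the type is the negative of the intersection form of $Z_\pa$.

\begin{proof}
The components are isomorphic to $E^{s-1}$. So it is enough to compute the degree along every morphism $C\to Y_\pa$, where $C$ is a copy of $E$.

Let $\G$ be a sheaf on $E\times C$, flat over $C$, with the fibres of the class $v=(\rho,d)$. Let $u\in\Hom(C,E)$ be the linear part of the map $t\mapsto a(\G_t)$. Numerically
$$c_1(\G)=d\,[0\times C]+\gamma\,[E\times0]+P(u)\,,$$
where $P(u)$ is orthogonal to both fibres and $P(u)^2=-2\deg u$. Put $w=(\gamma,{\rm ch}_2(\G))$. Let $(\,,\,)$ be the symmetric bilinear form with $(u,u)=\deg u$. By Riemann-Roch theorem the Euler form on $E\times C$ is symmetric, and it equals
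\begin{equation}\label{euler}\chi(\G,\G')=\la v,w'\ra+\la v',w\ra+2(u,u')\,.\end{equation}

Consider the chain \eqref{chain} over $C$, and let $(v_i,u_i,w_i)$ be the invariants of $\W_i$. Then $u_i$ is the linear part of $z_i$. The family $\W_s$ is constant, so $w_s=0$. The family $\W_0$ is the pull-back of $\OO_\PP(1)$, placed on $0\times C$. So $w_0=(0,\beta)$, where $\beta$ is the degree which we want to find.

The kernel of $\W_i\to\W_{i-1}$ is $\G_i=\mathcal A_i\otimes N_i$. Here $\mathcal A_i$ is the family of letters, and $N_i$ is the bundle on $C$ with the fibres $\Hom(A_i,\W_i)$. We have $\chi(\G_i,\W_i)=\chi(C,N_i^*\otimes N_i)=0$. Also $\chi(\G_i,\G_i)=0$, because both direct images of $\mathcal End(\mathcal A_i)$ on $C$ are trivial line bundles. Starting from $\chi(\W_s,\W_s)=0$, we get by descending induction
$$\chi(\W_i,\W_i)=0\,,\qquad\chi(\W_{i-1},\W_i)=0\,.$$
By \eqref{euler} this means
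$$\la v_i,w_i\ra=-(u_i,u_i)\,,\qquad\la v_{i-1},w_i\ra+\la v_i,w_{i-1}\ra=-2(u_{i-1},u_i)\,.$$
We divide the second equality by $r_i^2$ and sum over $i$. The first coordinate of $v_1$ is $r_1^2$, so $\la v_1,w_0\ra=r_1^2\beta$. Using \eqref{bi} we obtain
$$\beta-\sum_{i=1}^{s-1}b_i\,(u_i,u_i)=-2\sum_{i=1}^s\frac{(u_{i-1},u_i)}{r_i^2}\,.\qedhere$$
\end{proof}

For $\pa^{\min}$ we have $Y_\pa\simeq E^g$ and $b_i=n_i$. The type is
\begin{equation}\label{mintype}
\type(\OO(1))=\sum_{i=1}^{g+1}a_i^2+\sum_{i=1}^g(n_i-2)z_i^2\,.
\end{equation}
In the coordinates $z_i$ its matrix is tridiagonal, with the determinant $n$. Hence exactly $n^2$ translations of $E^g$ preserve this line bundle.

\section{Recovering $k$ and $E$}\label{torelli}
From now on $k\neq n-1$. Thus $n\geq3$, and some $n_i$ is greater than $2$. We write
\begin{equation}\label{blocks}
\frac nk=[\,\underbrace{2,\dots,2}_{d_1-1},\,\nu_1+2,\,\underbrace{2,\dots,2}_{d_2-1},\,\dots,\,\nu_{m-1}+2,\,\underbrace{2,\dots,2}_{d_m-1}\,]
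\end{equation}
with $m\geq2$ and $d_j,\nu_j\geq1$. A point of $X^{\min}$ is a tuple of effective divisors $(D_1,\dots,D_m)$ of degrees $d_j$, with the total sum $0$. Let $y_j\in E$ be the sum of $D_1+\dots+D_j$, so that $y_0=y_m=0$. The map
$$(y_1,\dots,y_{m-1})\colon X^{\min}\to B=E^{m-1}$$
is a fibre bundle with the fibre $\Pi=\prod_j\Pi_j$, where $\Pi_j=|\,d_j\,[0]\,|\simeq\PP^{d_j-1}$. It is therefore the Albanese map.

Let $\widetilde B$ be the identity component of $\{t\in E^m:\sum d_jt_j=0\}$. It acts on $X^{\min}$, translating $D_j$ by $t_j$. It is isogenous to $B$, and
\begin{equation}\label{cover}
X^{\min}\times_B\widetilde B=\widetilde B\times\Pi\,.
\end{equation}
The kernel of the isogeny is
\begin{equation}\label{Delta}
\Delta=\Big\{\big(\tfrac{\lambda_1}{d_1},\dots,\tfrac{\lambda_m}{d_m}\big)\;:\;\lambda_j\in\Lambda\,,\;\sum\lambda_j=0\Big\}\subset\prod_jE[d_j]\,.
\end{equation}

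\begin{lemma}\label{intrinsic}
The polarized variety $(X^{\min},\OO(1))$ determines the following rational class on $B$:
$$\omega=\sum_{j=1}^m\frac{(y_j-y_{j-1})^2}{d_j}+\sum_{j=1}^{m-1}\nu_j\,y_j^2\,.$$
\end{lemma}
\begin{proof}
The covering \eqref{cover} is \'etale. So the irreducible curves in $X^{\min}$ of canonical degree zero are exactly the images of curves in the slices $\widetilde B\times\{pt\}$. The class of $\OO(1)$ is the same on all slices. We compute it on the slice $D_j=d_j[t_j]$ by \eqref{mintype}, and we get $\sum d_jt_j^2+\sum\nu_jy_j^2$. This is the pull-back of $\omega$. Thus $\omega$ and $\OO(1)$ have the same degree on every curve of canonical degree zero. Every curve in $B$ is the image of such a curve, so this property determines $\omega$.
\end{proof}

The uniqueness argument below is a version of a classical one, concerning Voronoi's principal cone of quadratic forms. Primes refer to the data $(n,l,E')$.

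\begin{lemma}\label{recover}
Suppose that there is an isomorphism $X^{\min}\to X'^{\min}$ preserving $\OO(1)$. Let $\psi\colon B\to B'$ be the linear part of the induced map. Then $l\in\{k,k^*\}$. Moreover, there is an isomorphism $\varepsilon\colon E\to E'$ such that
$$y'_j\psi=\varepsilon y_j\;\text{ for all }j\,,\qquad\text{or}\qquad y'_j\psi=\varepsilon y_{m-j}\;\text{ for all }j\,.$$
If $m\geq3$, then $l=k$ in the first case, and $l=k^*$ in the second case.
\end{lemma}
\begin{proof}
Comparing the Albanese varieties we get $m'=m$. In particular $l\neq n-1$. By Lemma \ref{intrinsic} we have $\psi^*\omega'=\omega$.

The class $\omega$ is a combination, with positive weights, of some of the classes $(y_i-y_j)^2$, $0\leq i<j\leq m-1$. These classes are linearly independent. Let $|\omega|$ be the sum of the weights. Let $\zeta$ be the $1$-cycle in $B$ which is the sum of the coordinate axes and the diagonal. For a nonzero homomorphism $\ell=\sum f_iy_i\colon B\to E'$ we have
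$$\ell^2\cdot\zeta=\sum_i\deg f_i+\deg\Big(\sum_if_i\Big)\geq2\,.$$
Equality holds exactly when $\ell=\varepsilon(y_i-y_j)$ for an isomorphism $\varepsilon$. Hence
$$2|\omega|=\omega\cdot\zeta=\psi^*\omega'\cdot\zeta\geq2|\omega'|\,.$$
By symmetry this is an equality. So $\psi$ turns each linear form which occurs in $\omega'$ into a form $\varepsilon(y_i-y_j)$. By linear independence we get a bijection between the forms occurring in $\omega'$ and in $\omega$, and it preserves the weights.

If $m=2$, there is one form, with the weight $\nu_1+\frac1{d_1}+\frac1{d_2}$. The fibre $\Pi$ determines the unordered pair $d_1,d_2$. So \eqref{blocks} is determined up to reversal.

Let $m\geq3$. The forms and their weights are
$$\begin{array}{c|c|c|c}
y_1&y_{m-1}&y_j\;\;(1<j<m-1)&y_j-y_{j-1}\;\;(1<j<m)\\ \hline
\nu_1+1/d_1&\nu_{m-1}+1/d_m&\nu_j&1/d_j
\end{array}$$
Call three forms a triangle if their common kernel has codimension $2$. The triangles are $\{y_{j-1},y_j,y_j-y_{j-1}\}$ for $1<j<m$. The forms $y_j$ are exactly those which have the weight greater than $1$ or belong to two triangles. Two of them lie in a common triangle exactly when they are consecutive. Therefore the bijection preserves or reverses the sequence $y_1,\dots,y_{m-1}$. The forms $y_j-y_{j-1}$ show that $\varepsilon$ is the same for all $j$. Finally, the weights determine all $d_j$ and $\nu_j$, since $0<1/d_j\leq1$.
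\end{proof}

\section{Symmetries of the characteristic variety}
Let $H\simeq\Lambda/n\Lambda$ be the subgroup of $\PGL(V)$ generated by $S$ and $T$, which correspond to $1$ and $\eta$. The maps in the next lemma are known \cite{FO1,CKS1,CKS4}. We recall their construction, because we need their action on $H$.

\begin{lemma}\label{standard}
The following linear maps do not depend on $\tau$, and they normalize $H$.
\begin{enumerate}[(a)]
\item The maps $S$ and $T$. They are automorphisms of $Q_{n,k}(E,\tau)$.
\item The map $\iota\colon x_i\mapsto x_{ki}$. It is an isomorphism $Q_{n,k}(E,\tau)\to Q_{n,k^*}(E,\tau)$. If $k=k^*$, it acts on $H$ as the multiplication by $k$.
\item For an isomorphism $\varepsilon\colon E\to E'$, an isomorphism
$$\iota_\varepsilon\colon Q_{n,k}(E,\tau)\to Q_{n,k}(E',\varepsilon\tau)\,,$$
which acts on $H$ as $\varepsilon\colon\Lambda/n\Lambda\to\Lambda'/n\Lambda'$.
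\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) was noted in \S\ref{pure}. By the last formula of \eqref{theta}, the map $\iota$ sends the relation $f_{ij}$ for $k$ to the relation $-f_{kj,ki}$ for $k^*$. It conjugates $S$ to $S^{k^*}$ and $T$ to $T^k$. This proves (b).

In (c) we have $\varepsilon(z)=z/\gamma$, where $\gamma=m_1+m_2\eta$ and $\gamma\eta'=m_3+m_4\eta$, for integers with $m_1m_4-m_2m_3=1$. Since $m_2\eta'-m_4=-1/\gamma$, the function
$$R'(z)=\gamma\,e(m_2\tau z)\,R(\gamma z)$$
satisfies \eqref{Rtype} with $\eta'$, $\tau/\gamma$, $S'=S^{m_1}T^{m_2}$ and $T'=S^{m_3}T^{m_4}$. Its residue at $0$ is $1$. We have $S'T'=e(\frac kn)T'S'$, so some linear map $\iota_\varepsilon$ conjugates $S'$ and $T'$ to multiples of $S$ and $T$. By Lemma \ref{residue} it conjugates $R'$ to the $R$-matrix of $(E',\tau/\gamma)$. Finally, $R'(-h/\gamma)$ is a nonzero multiple of $R(-h)$.
\end{proof}

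\begin{theorem}\label{symmetries}
Let $G\subset\PGL(V)$ be the stabilizer of $X^{\min}$. Every element of $G$ can be written uniquely as $x\,\iota_\varepsilon\,\iota^j$, where $x\in H$, $\varepsilon\in\Aut(E)$ and $0\leq j<\kappa$.
\end{theorem}
\begin{proof}
The listed elements preserve $X^{\min}$, since it is the largest component of the point scheme and it does not depend on $\tau$. They are distinct. Indeed, $\Aut(E)$ acts faithfully on $\Lambda/n\Lambda$ for $n\geq3$, and only $\pm1$ act as scalars, while $k\not\equiv\pm1$ if $\kappa=2$. It remains to prove that
\begin{equation}\label{bound}|G|\leq\kappa\,n^2\,|\Aut(E)|\,.\end{equation}

The variety $X^{\min}$ is irreducible. It spans $\PP$, because it is $H$-invariant. So $G$ acts on it faithfully. Let $G_1\subset G$ be the subgroup which acts on $B$ by translations. By Lemma \ref{recover} its index is at most $\kappa|\Aut(E)|$ for $m\geq3$, and at most $|\Aut(E)|$ for $m=2$.

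Take an element of $G_1$. After composing it with an element of $\widetilde B$, we get an automorphism of $X^{\min}$ over $B$. Its pull-back to \eqref{cover} is a morphism from $\widetilde B$ to the affine group $\Aut(\Pi)$. It is therefore a constant $\varphi\in\Aut(\Pi)$, which commutes with $\Delta$.

The automorphism $\varphi$ permutes the factors $\Pi_j$ of positive dimension. Let $m\geq3$. By \eqref{Delta} the group $\Delta$ maps onto $E[d_i]\times E[d_j]$ for $i\neq j$, and $E[d_j]$ acts faithfully on $\Pi_j$. Hence the permutation is trivial. If $m=2$, it can be nontrivial only for $d_1=d_2\geq2$, and then $\kappa=2$. In both cases the elements of $G_1$ with the trivial permutation form a subgroup $G_0$, of index at most $\kappa|\Aut(E)|$ in $G$.

For an element of $G_0$, the $j$-th component of $\varphi$ commutes with $E[d_j]$. This group acts on $\Pi_j$ by the irreducible Heisenberg representation, so it is its own centralizer in $\PGL_{d_j}$. Consequently every element of $G_0$ translates each $D_j$ by a constant. It lifts to a translation of $E^g$ which preserves the pull-back of $\OO(1)$. By \eqref{mintype} we get $|G_0|\leq n^2$, and \eqref{bound} follows.
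\end{proof}

\section{Recovering $\tau$}\label{tausection}
The automorphism $\sigma$ alone does not determine $c\tau$. For $k=1$ it gives only $(n-2)\tau$. The missing information comes from the effect of a single move on the whole space of relations.

Let $\U$ and $\U'$ be non-isomorphic stable bundles of a class $v$, of rank $\rho\geq2$. There is a unique vector $\alpha$ with $\la\alpha,v\ra=1$ and with the first coordinate strictly between $0$ and $\rho$. Let $A$ and $A'$ be stable bundles of the class $\alpha$, such that $a(A')-a(A)=a(\U')-a(\U)$. Lemma \ref{twist} and a comparison of types give the exact sequences
\begin{gather*}
0\to A\to\U\xrightarrow{\;\pi\;}M\to0\,,\\
0\to A\xrightarrow{\;\jmath\;}\U'\xrightarrow{\;\pi'\;}M'\to0\,,\qquad
0\to A'\to\U'\xrightarrow{\;\pi''\;}M\to0\,,
\end{gather*}
where $M$ and $M'$ are non-isomorphic stable bundles. The spaces $\Hom(A,\U')$ and $\Hom(\U,M)$ are spanned by $\jmath$ and $\pi$.

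\begin{lemma}\label{triangular}
We have
\begin{enumerate}[(i)]
\item $\Rel(A,A')\subset\Rel(\U,\U')$,
\item $(\pi\otimes\pi')\Rel(\U,\U')=\Rel(M,M')$,
\item $M|_0\otimes\jmath(A|_h)\subset(\pi\otimes1)\Rel(\U,\U')$.
\end{enumerate}
Consequently $\dim\Rel(\U,\U')\geq\binom\rho2$. If equality holds, then
$$\Rel(\U,\U')\cap(A|_0\otimes\U'|_h)=\Rel(A,A')\,.$$
\end{lemma}
\begin{proof}
Let $b\in A'|_0$, and let $p$ be arbitrary. The map $\pi''\phi_{p,b}$ has no pole, so it is a multiple of $\pi$. Hence $\phi_{p,b}$ restricts to a meromorphic map $A\to A'$. By uniqueness the restriction is $\phi_{p|_A,b}$. Thus $R_{\U,\U'}$ restricts to $R_{A,A'}$, which gives (i).

Now let $p\in(M|_0)^*$, and let $b$ be arbitrary. The restriction of $\phi_{p,b}$ to $A$ has no pole. So it equals $\lambda(p,b)\,\jmath$, where $\lambda$ is a bilinear form. In particular $\phi_{p,b}$ induces a meromorphic map $M\to M'$, which is $\phi_{p,\pi'b}$. This gives (ii). For $x\in A|_h$ we get
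$$(\pi\otimes1)R_{\U,\U'}(x\otimes b)=\lambda(\,\cdot\,,b)\otimes\jmath(x)\,.$$
So (iii) holds, unless there is $p\neq0$ with $\lambda(p,b)=0$ for all $b$. In that case every $\phi_{p,b}$ factors through $M$, and $\pi''\phi_{p,b}$ gives a meromorphic endomorphism of $M$. Its trace is an elliptic function with at most one simple pole. So its residue $-p(\pi''b)$ vanishes for all $b$, which is impossible.

By (i)--(iii) we have
\begin{align*}
\dim\Rel(\U,\U')&\geq\dim\big(\Rel(\U,\U')\cap(A|_0\otimes\U'|_h)\big)+\rk A\cdot\rk M+\dim\Rel(M,M')\\
&\geq\dim\Rel(A,A')+\rk A\cdot\rk M+\dim\Rel(M,M')\,.
\end{align*}
Both remaining claims follow by induction on the rank. For rank one the inequality is trivial.
\end{proof}

\begin{theorem}\label{tau}
Let $k\neq n-1$. Then $\Rel(\tau)=\Rel(\tau')$ if and only if $c(\tau-\tau')\in\Lambda$.
\end{theorem}
\begin{proof}
Let $u=n/c$, so that $(k+1)u\equiv0\bmod n$. By \eqref{theta} the element $f_{ij}(\tau+\frac un)$ is a nonzero multiple of $f_{ij}(\tau)$. Similarly $f_{ij}(\tau+\frac un\eta)$ is a nonzero multiple of $f_{i+u,j-u}(\tau)$; here one replaces the index $t$ by $t-u$. This proves sufficiency.

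Assume that $\Rel(\tau)=\Rel(\tau')$. For $v=(n,-k)$ the vector $\alpha$ is the last vector of $\pa^{\min}$. Its first coordinate is $n-k^*\geq2$, and
$$\la\alpha,(n,-k-1)\ra=k^*+1-n\,.$$
The space $\Rel$ determines $\sigma$. By Theorem \ref{points}(iii) the map $\sigma$ translates $D_m$ by $(k^*+1-n)\tau$. The divisor $D_m$ is arbitrary, since $m\geq2$. Hence
\begin{equation}\label{first}(k^*+1-n)(\tau-\tau')\in\Lambda\,.\end{equation}

Fix a stable subbundle $A\subset\W$ of the class $\alpha$. By \eqref{upper} and Lemma \ref{triangular}
$$\Rel\cap\,(A|_0\otimes V)=\Rel(A,A')\subset A|_0\otimes A'|_h\,.$$
The maps $\phi_{p,b}\colon A\to A'$ span $\Hom(A(-[0]),A')$. This space has the dimension $(\rk A)^2>1$, so its evaluation map cannot be injective. By Lemma \ref{twist} it is surjective. Hence $A'|_h$ is the smallest subspace $V_1\subset V$ with $\Rel(A,A')\subset V\otimes V_1$. So $\Rel$ determines $A'|_h$. This is the fibre at $0$ of the subbundle $\Theta A'\subset\W$. By \eqref{Theta}
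$$a(\Theta A')=a(A)+h+(k^*+1-n)\tau=a(A)+(k^*+1)\tau\,.$$

A stable subbundle of $\W$ of the class $\alpha$ is determined by its fibre at $0$. Indeed, suppose that $A_1\neq A_2$ have the same fibre. Then the nonzero map $A_2\to\W/A_1$ vanishes at $0$, and so it gives a nonzero map $A_2\to(\W/A_1)(-[0])$. This contradicts stability, because the pairing of the classes of these two bundles is $1-k^*(n-k^*)<0$. Therefore
$$(k^*+1)(\tau-\tau')\in\Lambda\,.$$
Together with \eqref{first} this gives $c(\tau-\tau')\in\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isomorphisms}]
The conditions in (i) are sufficient by Lemma \ref{standard} and Theorem \ref{tau}.

Suppose that the algebras are isomorphic. Two connected graded algebras, finitely generated in degree one, which are isomorphic as algebras, are isomorphic as graded algebras \cite{BZ}. A graded isomorphism gives a projective equivalence of the point schemes, and hence of their largest components. By Lemma \ref{recover} we have $l\in\{k,k^*\}$ and $E\simeq E'$.

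After composing with the maps (b) and (c) of Lemma \ref{standard}, we may assume that $l=k$ and $\eta'=\eta$. Then the isomorphism belongs to $G$. By Theorem \ref{symmetries} it has the form $x\,\iota_\varepsilon\,\iota^j$. Such a map sends $\Rel(\tau)$ to $\Rel(\varepsilon\tau)$. By Theorem \ref{tau} the latter space equals $\Rel(\tau')$ if and only if $\varepsilon(c\tau)=c\tau'$. This proves (i) and the first claim of (ii). Taking $\tau'=\tau$ and counting the elements we obtain the second claim.
\end{proof}

\begin{thebibliography}{CKS4}

\bibitem[Al]{Al} K.~Altmann, \emph{P-resolutions of cyclic quotients from the toric viewpoint}, in: Singularities (Oberwolfach, 1996), Progr. Math. 162, Birkh\"auser, 1998.

\bibitem[ATV]{ATV} M.~Artin, J.~Tate, M.~Van den Bergh, \emph{Some algebras associated to automorphisms of elliptic curves}, in: The Grothendieck Festschrift I, Progr. Math. 86, Birkh\"auser, 1990, 33--85.

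\bibitem[At]{At} M.~F.~Atiyah, \emph{Vector bundles over an elliptic curve}, Proc. London Math. Soc. (3) 7 (1957).

\bibitem[BC]{BC} K.~Behnke, J.~A.~Christophersen, \emph{M-resolutions and deformations of quotient singularities}, Amer. J. Math. 116 (1994).

\bibitem[BZ]{BZ} J.~Bell, J.~J.~Zhang, \emph{An isomorphism lemma for graded rings}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem[CKS1]{CKS1} A.~Chirvasitu, R.~Kanda, S.~P.~Smith, \emph{Feigin and Odesskii's elliptic algebras}, arXiv:1812.09550.

\bibitem[CKS2]{CKS2} A.~Chirvasitu, R.~Kanda, S.~P.~Smith, \emph{The characteristic variety for Feigin and Odesskii's elliptic algebras}, arXiv:1903.11798.

\bibitem[CKS3]{CKS3} A.~Chirvasitu, R.~Kanda, S.~P.~Smith, \emph{Elliptic R-matrices and Feigin and Odesskii's elliptic algebras}, arXiv:2006.12283.

\bibitem[CKS4]{CKS4} A.~Chirvasitu, R.~Kanda, S.~P.~Smith, \emph{Modular properties of elliptic algebras}, in: Recent Advances in Noncommutative Algebra and Geometry, Contemp. Math., Amer. Math. Soc.

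\bibitem[Ev]{Ev} J.~D.~Evans, \emph{Lectures on Lagrangian torus fibrations}, Cambridge Univ. Press, 2023.

\bibitem[FO1]{FO1} B.~L.~Feigin, A.~V.~Odesskii, \emph{Sklyanin elliptic algebras}, Funct. Anal. Appl. 23 (1989).

\bibitem[FO2]{FO2} B.~L.~Feigin, A.~V.~Odesskii, \emph{Vector bundles on elliptic curve and Sklyanin algebras}, arXiv:q-alg/9509021.

\bibitem[FP]{FP} G.~Felder, V.~Pasquier, \emph{A simple construction of elliptic $R$-matrices}, arXiv:hep-th/9402011.

\bibitem[HP]{HP} P.~Hacking, Yu.~Prokhorov, \emph{Smoothable del Pezzo surfaces with quotient singularities}, Compos. Math. 146 (2010).

\bibitem[KSB]{KSB} J.~Koll\'ar, N.~I.~Shepherd-Barron, \emph{Threefolds and deformations of surface singularities}, Invent. Math. 91 (1988).

\bibitem[P1]{P1} A.~Polishchuk, \emph{Poisson structures and birational morphisms associated with bundles on elliptic curves}, Int. Math. Res. Not. (1998).

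\bibitem[P2]{P2} A.~Polishchuk, \emph{Classical Yang-Baxter equation and the $A_\infty$-constraint}, Adv. Math. 168 (2002).

\bibitem[P3]{P3} A.~Polishchuk, \emph{Abelian varieties, theta functions and the Fourier transform}, Cambridge Univ. Press, 2003.

\bibitem[ST]{ST} P.~Seidel, R.~Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001).

\bibitem[Sm]{Sm} S.~P.~Smith, \emph{Point modules over Sklyanin algebras}, Math. Z. 215 (1994).

\bibitem[SS]{SS} S.~P.~Smith, J.~T.~Stafford, \emph{Regularity of the four dimensional Sklyanin algebra}, Compositio Math. 83 (1992).

\bibitem[SSt]{SSt} S.~P.~Smith, J.~M.~Staniszkis, \emph{Irreducible representations of the 4-dimensional Sklyanin algebra at points of infinite order}, J. Algebra 160 (1993).

\bibitem[We]{We} A.~Weber, \emph{Link patterns and elliptic Hecke algebra}, arXiv preprint, April 2024.

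\end{thebibliography}

\end{document}
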